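# Speed and dimension of escape in the Eremenko–Lyubich class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every transcendental entire function $f$ with bounded singular set, we identify the Hausdorff dimension of the slow escaping set and prove a sharp bound on how dimension can grow with escape rate. We deduce that $\dim I(f)$ equals the eventual dimension of $f$, and also equals $\lim_{\lambda\to0}\dim J(\lambda f)$. We show that $\dim I(f)$ takes every value in $[1,2)$ on a single quasiconformal equivalence class. This answers both questions posed by Rempe and Stallard in 2010. For exponential maps, we show that a set of points with prescribed escape rate never has dimension strictly between 1 and 2, answering a question of Barański and Karpińska.

## 1. Introduction

Let $\mathcal B$ be the class of transcendental entire functions with bounded singular set. Write $J(f)$ for the Julia set, $I(f)=\{z:f^n(z)\to\infty\}$ for the escaping set, and $\dim$ for Hausdorff dimension. For a sequence $b_n\to\infty$, put
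$$I^b(f)=\{z\in I(f): |f^n(z)|\le b_n\text{ for all large }n\}.$$
The *slow* and *moderately slow* escaping sets $L(f)$ and $M(f)$ consist of the escaping points with $\log|f^n(z)|=O(n)$ and $\log\log|f^n(z)|=O(n)$, respectively. The *fast* escaping set $A(f)$ consists of the points whose orbits, after a finite delay, dominate the iterates of the maximum modulus function started at a large radius. See [BR] for a survey.

Let $J_R(f)=\{z:|f^n(z)|\ge R\text{ for all }n\ge1\}$. For $f\in\mathcal B$ and large $R$, this set lies in $J(f)$ [EL]. Define
$$\operatorname{edim}f=\lim_{R\to\infty}\dim J_R(f),\qquad \Theta(f)=\lim_{R\to\infty}\dim\{z\in J_R(f):z\text{ has bounded orbit}\}.$$
The first number is the *eventual dimension* of [RS]. The second is a version of the *eventual hyperbolic dimension*, which I understand originates in unpublished work of De Zotti and Rempe on Poincaré functions.

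### Previous results

We have $\dim I(f)=2$ for exponential maps [Mc] and for all $f\in\mathcal B$ of finite order [Ba, Sc, BKS]. Every value in $[1,2]$ occurs in $\mathcal B$ [RS], and even for functions with finitely many singular values [FS].

Bergweiler and Peter [BP] proved that $\dim I^b(f)\ge1$ for all $f\in\mathcal B$. For exponential maps, Sixsmith [Si] and Barański and Karpińska [BK] obtained matching upper bounds for certain two-sided rate conditions. The limit $\dim(J(\lambda f)\setminus I(\lambda f))\to1$ as $\lambda\to0$ was proved for $f=\exp$ in [UZ], and recently for functions with finitely many tracts and regular logarithmic transform in [BCW].

We answer three questions.

1. Can $\dim I(f)\ne\operatorname{edim}f$ for $f\in\mathcal B$? [RS, Question 1.6]
2. Suppose $f,g\in\mathcal B$ are *quasiconformally equivalent*, meaning that $\psi\circ f=g\circ\phi$ with $\phi,\psi:\mathbb C\to\mathbb C$ quasiconformal. Is $\dim I(f)=\dim I(g)$? [RS, Question 1.7], [BKS, §5]
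3. Can a set of points with prescribed escape rate under exponential iteration have dimension in $(1,2)$? [BK, §2]

For meromorphic functions with poles, related results appear in [MU] and a counterexample to the analogue of Question 2 in [AC]. Those arguments use the poles.

### New results

**Theorem A.** *Let $f\in\mathcal B$ and $\Theta=\Theta(f)$. Then $\Theta\ge1$, and the following hold.*

*(a) If $b_n\to\infty$ and $p=\liminf(\log\log b_n)^{1/n}<\infty$, then*
$$\Theta\le\dim I^b(f)\le1+p(\Theta-1).$$

*(b) We have*
$$\dim I(f)=\operatorname{edim}f=\lim_{\lambda\to0}\dim J(\lambda f),$$
$$\dim L(f)=\dim M(f)=\Theta=\lim_{\lambda\to0}\dim\big(J(\lambda f)\setminus I(\lambda f)\big).$$

*(c) Suppose $f$ has finite order and, for some $c>0$, $|zf'(z)/f(z)|\ge|z|^c$ whenever $|f(z)|$ is large. Then $\dim(I(f)\setminus A(f))=\Theta$. For $\lambda e^z$ and $ae^z+be^{-z}$, this dimension is $1$.*

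In particular, all speed limits with $\log\log\log b_n=o(n)$ give the same dimension, with no assumption on the growth or geometry of $f$.

Next let $G=\{\operatorname{Re}z>0,\ |\operatorname{Im}z|<\pi\}$, with $\partial G$ oriented clockwise. Let $E$ be the classical entire function given outside $\overline G$ by
$$E(z)=\frac1{2\pi i}\int_{\partial G}\frac{\exp(e^t)}{t-z}\,dt .$$

**Theorem B.** *As $g$ ranges over the entire functions quasiconformally equivalent to $E\in\mathcal B$, the set of values of $\dim I(g)$ is exactly $[1,2)$.*

The next theorem shows that Theorem A(a) is sharp for every $p$, and that slow points can have larger dimension than fast points. The latter was known only at the finer level of gauge functions [BP].

**Theorem C.** *(a) For every $p>1$ there is $f\in\mathcal B$ with $\Theta(f)=1+1/p$ and $\dim I^b(f)=2$, where $\log\log b_n=np^n$.*

*(b) For every sequence $a_n\to\infty$ there is $f\in\mathcal B$ with $\dim L(f)=2$ and*
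$$\dim\{z:|f^n(z)|\ge a_n\text{ for all large }n\}\le1.$$
*In particular, $\dim A(f)=1$ and $\dim I(f)=2$ can hold together.*

Finally, let $\lambda_n\neq0$ be arbitrary, and put $z_0=z$ and $z_n=\lambda_ne^{z_{n-1}}$. As in [BK], let $I_a^b=\{z:a_n\le|z_n|\le b_n\text{ for all large }n\}$.

**Theorem D.** *Suppose $\inf a_n>0$ and $(a_1\cdots a_n)^{1/n}\to\infty$. Then $\dim I_a^b=2$ if the following condition holds, and $\dim I_a^b\le1$ otherwise.*

$(*)$ *There are $a'_n\to\infty$ and $b'_n$ such that, for all large $n$, we have $a_n\le a'_n<b'_n\le b_n$, and the interval*
$$V_n=\big[\log|a'_{n+1}/\lambda_{n+1}|,\ \log|b'_{n+1}/\lambda_{n+1}|\big]$$
*meets $[-a'_n/2,a'_n/2]$ and has length at least $b'_n/2$.*

*If $\lambda_n=\lambda$, $a_n\to\infty$ and $a_{n+1}\le|\lambda|e^{a_n}$, then $(*)$ holds exactly when, for some $N$, the sequence $c_N=a_N$, $c_{n+1}=a_{n+1}e^{c_n}$ satisfies $c_n\le b_n$ for all $n\ge N$.*

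Under the standing assumptions of [BK], the dimension is at least 1 [BK, Corollary 2.6]. It is therefore exactly 1 or 2.

All three questions thus have negative answers. We do not settle Question 2 for functions with finitely many singular values.

**Conventions.** $H^s(X)=\inf\sum(\operatorname{diam}U_j)^s$, taken over all countable covers of $X$, denotes Hausdorff content. The constants $c,C>0$ may change from line to line. Nonconstant entire maps preserve dimension under images and preimages, so we may discard finitely many initial points of each orbit.

## 2. Logarithmic coordinates and loops

Conjugating by a dilation, assume that $f(0)$ and the singular values lie in $\overline{\mathbb D}$. This affects none of our statements. Let $\mathbb H$ be the right half-plane and $\mathcal T=\{z:|f(e^z)|>1\}$.

By [EL, §2], there is a $2\pi i$-periodic map $F:\mathcal T\to\mathbb H$ with $e^{F(z)}=f(e^z)$. Each component of $\mathcal T$ is disjoint from its $2\pi i\mathbb Z$-translates and is mapped conformally onto $\mathbb H$. The inverse branch $\varphi_z:\mathbb H\to\mathcal T$ taking $F(z)$ to $z$ satisfies
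$$|\varphi_z'(w)|\le4\pi/\operatorname{Re}w.\tag{1}$$
Since $f$ is transcendental and $\mathcal T$ contains no vertical line, continuity gives:
$$\text{for large }x\text{ and }0<y\le2x,\text{ some }\zeta\text{ has }\operatorname{Re}\zeta=x,\ \operatorname{Re}F(\zeta)=y.\tag{2}$$

Write $w\equiv w'$ if $w-w'\in2\pi i\mathbb Z$. In Sections 2–6 we put
$$z_n=F^n(z),\qquad Y_n=\operatorname{Re}z_n=\log|f^n(e^z)|,\qquad D_n=|(F^n)'(z)|.$$

The following lemma lets us close an escaping orbit into many loops. Using lengths of level curves in this setting is in the spirit of [BKZ].

**Lemma 1.** *There is an absolute constant $C_1\ge1$ with the following property. Let $\varphi$ be univalent on $\mathbb H$, and let $Y=\operatorname{Re}w\ge\operatorname{Re}q\ge30$. Then there is a set $\Gamma\subset D(w,3Y)$ of points $w'\equiv q$ such that*
$$|\varphi(w')-\varphi(w)|\le C_1Y|\varphi'(w)|\qquad(w'\in\Gamma),$$
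$$\sum_{w'\in\Gamma}|\varphi'(w')|^s\ge C_1^{-1}Y|\varphi'(w)|^s\qquad(1\le s\le3).$$

*Proof.* Put $d=Y|\varphi'(w)|$. Consider the rectangle $\operatorname{Re}q\le\operatorname{Re}\zeta\le2Y$, $|\operatorname{Im}(\zeta-w)|\le Y$, with left side $\gamma$. Its horizontal crosscuts form a family of modulus greater than 1, and so do their images. By Koebe's theorem on the part $\operatorname{Re}\zeta\ge Y$, each image has diameter at least $cd$ and meets $D(\varphi(w),Cd)$.

A family of curves that all cross a round annulus with ratio of radii $e^7$ has modulus at most $2\pi/7<1$. Hence $\varphi(\gamma)$ meets $\overline D(\varphi(w),e^7Cd)$ and has diameter at least $e^{-7}cd/2$. After changing the constants, $\gamma$ has a subarc $\gamma'$ whose image has length at least $cd$ and lies in $D(\varphi(w),Cd)$.

Let $\Gamma$ consist of the points $w'\equiv q$ within distance $\pi$ of $\gamma'$. Since $|\varphi'|\asymp|\varphi'(w')|$ on $\overline D(w',\pi)$, we get $\sum_\Gamma|\varphi'(w')|\ge cd$. As $\#\Gamma\le Y$, Hölder's inequality gives the second assertion.

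Finally, $\operatorname{Re}\zeta\,|\varphi'(\zeta)|\asymp\operatorname{dist}(\varphi(\zeta),\partial\varphi(\mathbb H))$. This distance is $O(d)$ at $w$, and hence on $\gamma'$. So $|\varphi'|=O(d)$ within distance $\pi$ of $\gamma'$, which gives the first assertion. ∎

Put $\tau=4\pi C_1$ and $\rho=\tau+5$. Fix an absolute constant $R_0$ much larger than $\rho$. From now on, heights $R$ are at least $R_0$.

Call a finite or infinite orbit *$R$-high* if all its points have real part at least $R$. Suppose $z_0,\dots,z_n$ is $R$-high. By (1), the inverse branch $g$ of $F^n$ with $g(z_n)=z_0$ exists on $D(z_n,R_0/2)$, and each of its steps contracts by a factor at most $1/(2\rho)$. By Koebe's theorem,
$$\frac{|a-b|}{2D_n}\le|g(a)-g(b)|\le\frac{2|a-b|}{D_n}\qquad\text{for }a,b\in\overline D(z_n,2\rho).\tag{3}$$

Define
$$Z_n^{R,s}(U,w)=\sum|(F^n)'(z)|^{-s},$$
summing over $z\in U$ such that $z_0,\dots,z_n$ is $R$-high and $z_n\equiv w$. By (1), for $\delta>0$,
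$$Z_n^{R,s+\delta}\le(4\pi/R)^{n\delta}Z_n^{R,s}.\tag{4}$$

Let $\Delta_q=\overline D(q,2\rho)$. A point $z$ counted in $Z_n^{R,s}(D(q,\rho),q')$, with $n\ge1$, defines a contraction
$$g_z:\Delta_{q'}\to\Delta_q,\qquad g_z(w)=g(w+z_n-q').$$
It satisfies $F^n(g_z(w))\equiv w$ and has lower Lipschitz constant $\ell(g_z):=1/(2D_n)$. The corresponding orbit segments are $(R-2\rho)$-high and have bounded real parts.

An *$s$-system of height $R$* is a finite family of such maps $\Delta_q\to\Delta_q$, with a common $n$, pairwise disjoint images, and $\sum\ell(g_z)^s\ge2$. Its limit set has dimension at least $s$ [Fa, Proposition 9.7]. It consists of points whose orbits are $(R-2\rho)$-high with bounded real parts. Thus $s$-systems of arbitrarily large height can exist only if $s\le\Theta$.

**Lemma 2.** *Put $C_2=16\lceil\rho\rceil$. If $0<s\le3$ and there is no $s$-system of height $R$, then $Z_n^{R,s}(D(q,\rho),q)\le C_2$ for all $q$ and $n\ge1$. In particular, this bound holds if $\Theta<s\le3$ and $R$ is large.*

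*Proof.* Write $z_n=q+2\pi ik$, and sort the terms by $k$ modulo $\lceil\rho\rceil$. Within one class, distinct discs $\Delta_q+2\pi ik$ are disjoint. Distinct inverse branches on the same disc also have disjoint images. If the sum exceeded $C_2$, one class would contain finitely many terms with sum greater than 16. These would give an $s$-system. ∎

For an infinite $R_0$-high orbit, put
$$\omega(z)=\liminf_{n\to\infty}\frac{\log Y_n}{\log D_n}.$$
Since $D_n\to\infty$, this is constant along orbits and vanishes on non-escaping orbits.

**Proposition 3.** *Let $1\le s\le3$, and suppose $\sum_nZ_n^{R,s}(D(q,3),q)<\infty$ for every $q$. For $0\le\varepsilon<1$, the set of points with infinite $(R+\rho)$-high orbit and $\omega\le\varepsilon$ has dimension at most*
$$\sigma=1+\frac{s-1}{1-\varepsilon}.$$

*Proof.* By increasing $\varepsilon$ slightly, it suffices to treat $\omega<\varepsilon$. Replacing $z$ by a suitable iterate, we may assume $Y_n\ge Y_0-1$ for all $n$. Choose $q$ from a countable dense set with $|z-q|<2$ and $\operatorname{Re}q\le Y_0-1$. It suffices to consider the points belonging to one $q$.

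Let $\nu$ be the finite measure obtained by placing mass $|(F^n)'(z')|^{-s}$ at each $z'$ counted in $Z_n^{R,s}(D(q,3),q)$, for every $n$.

Take a large $n$ with $Y_n\le D_n^\varepsilon$, and put $r=Y_n/D_n$. Apply Lemma 1 to $\varphi=\varphi_{z_{n-1}}$, $w=z_n$ and $q$. By (1), the points $\varphi(w')$, $w'\in\Gamma$, lie within $\tau$ of $z_{n-1}$. Pull them back along $z_0,\dots,z_{n-1}$. By (3), we obtain distinct points of $\overline D(z,2C_1r)$, all counted in $Z_n^{R,s}(D(q,3),q)$, and
$$\nu(\overline D(z,2C_1r))\ge cY_nD_n^{-s}=cr^sY_n^{1-s}\ge cr^\sigma.$$
The last step uses $Y_n\le r^{-\varepsilon/(1-\varepsilon)}$.

This holds for arbitrarily small $r$. By the $5r$-covering lemma, the set of such $z$ has finite $\sigma$-dimensional Hausdorff measure. ∎

We record a consequence, for $1\le s\le3$:
$$\text{if }\ \sum_{f(z)=w}\Big|\frac{f(z)}{zf'(z)}\Big|^s\to0\ \text{ as }w\to\infty,\quad\text{then }\Theta\le s.\tag{5}$$
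Indeed, the hypothesis gives $Z_n^{R,s}(D(q,3),q)\le2^{-n}$ for large $R$, so Proposition 3 applies with $\varepsilon=0$.

**Lemma 4.** *If $0<s<\max(1,\Theta)$, there are $s$-systems of arbitrarily large height. In particular, $\Theta\ge1$.*

*Proof.* Suppose $1\le s<\Theta$ and there is no $s$-system of height $R$. Lemma 2, (4) and Proposition 3 then give $\Theta\le s+\delta$ for all $\delta>0$, a contradiction.

Now let $s<1$. For large $x$, use (2) to choose $q$ with $\operatorname{Re}q=\operatorname{Re}F(q)=x$. The unbounded curve $\varphi_q(x+i\mathbb R)$ has a subarc of length 1 through $q$. Discretizing as in Lemma 1 gives $Z_1^{x-2,1}(D(q,\rho),q)\ge c$. By (4), the same sum with exponent $s$ tends to infinity with $x$. Apply Lemma 2. ∎

The next step concatenates iterated function systems, as in [BP, RU].

**Proposition 5.** *For every sequence $b_n\to\infty$, we have $\dim I^b(f)\ge\Theta$.*

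*Proof.* Fix $0<s<\Theta$. Choose $s$-systems $\mathcal G_k$ on discs $\Delta_{q_k}$, with large heights tending to infinity.

We first connect consecutive systems. Choose $x_0=\operatorname{Re}q_k,\ x_1,\dots,x_m=\operatorname{Re}q_{k+1}$, with $m\ge1$ and $\min(x_0,x_m)\le x_{j+1}\le2x_j$. By (1) and (2), a point with real part within 1 of $x_{j+1}$ has a $2\pi i\mathbb Z$-translate with a preimage whose real part is within 1 of $x_j$. Working backwards from $q_{k+1}$ and using periodicity, we get an orbit from $D(q_k,\rho)$ to a translate of $q_{k+1}$. It defines a contraction $h_k:\Delta_{q_{k+1}}\to\Delta_{q_k}$. The heights of these orbits tend to infinity.

Let $\mathcal F_1,\mathcal F_2,\dots$ be the sequence consisting of $N_1$ copies of $\mathcal G_1$, then $\{h_1\}$, then $N_2$ copies of $\mathcal G_2$, then $\{h_2\}$, and so on. Put $S_j=\sum_{g\in\mathcal F_j}\ell(g)^s$. Let $\delta_j$ be the least distance between the images of two members of $\mathcal F_j$, with $\delta_j=1$ for singletons.

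Each copy of $\mathcal G_k$ has $S_j\ge2$. We can therefore choose the $N_k$ so large that:

- $\inf_jS_1\cdots S_{j-1}\delta_j^s>0$;
- for $n\ge N_k$, $\log b_n$ exceeds every real part occurring in the orbit segments of $\mathcal G_{k+1}$ and $h_{k+1}$.

Let $X$ be the limit set of the compositions $g_1\circ g_2\circ\cdots$, where $g_j\in\mathcal F_j$. The second condition gives $\exp X\subset I^b(f)$.

Choose the $g_j$ independently with probabilities $\ell(g_j)^s/S_j$. This defines a non-atomic probability measure $\nu$ on $X$. Suppose the codes of the points of $U\subset X$ first differ at place $j$. Then
$$\nu(U)\le\prod_{i<j}\frac{\ell(g_i)^s}{S_i}\le C\Big(\delta_j\prod_{i<j}\ell(g_i)\Big)^s\le C(\operatorname{diam}U)^s.$$
Hence $\dim X\ge s$. ∎

## 3. Proof of Theorem A

For $\Theta<s\le3$, Lemma 2 with a slightly smaller exponent and (4) show that Proposition 3 applies for large $R$. Therefore
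$$\dim\{z:Y_n\to\infty,\ \omega(z)\le\varepsilon\}\le1+\frac{\Theta-1}{1-\varepsilon},\tag{6}$$
$$\lim_{R\to\infty}\dim(J_R(f)\setminus I(f))=\Theta.\tag{7}$$

**Part (a).** The lower bound is Proposition 5. Suppose $\omega(z)>\varepsilon$, where $1-1/p<\varepsilon<1$. By (1), for all large $n$,
$$\log D_n-\log D_{n-1}\ge\log(Y_n/4\pi)\ge\varepsilon\log D_n.$$
Thus $\log Y_n\ge\varepsilon\log D_n\ge c(1-\varepsilon)^{-n}$. Since $1/(1-\varepsilon)>p$, we have $e^z\notin I^b(f)$. So (6) applies to $I^b(f)$ with $\varepsilon=1-1/p$.

**Part (b).** By (7), $\operatorname{edim}f=\max(\dim I(f),\Theta)$. By Proposition 5, this equals $\dim I(f)$. The sets $L(f)$ and $M(f)$ lie between the sets $I^b(f)$ for $b_n=n$ and $b_n=\exp\exp(n^2)$. By (a), both have dimension $\Theta$.

For each $\lambda\neq0$ and $K>1$, there is a $K$-quasiconformal map of the plane conjugating $f$ to $\lambda f$ on some $J_R(f)$ [RS, Corollary 2.2]. Such a map changes dimension by at most a factor $K$. Hence $\dim I(\lambda f)=\dim I(f)$ and $\Theta(\lambda f)=\Theta$. Both limit formulas will therefore follow from
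$$\limsup_{\lambda\to0}\dim(J(\lambda f)\setminus I(\lambda f))\le\Theta.\tag{8}$$

Fix $\Theta<s<s+\delta\le3$. Choose $R$ so large that the bound in Lemma 2 holds at height $R-\rho$, and $C_1(4\pi/R)^\delta<1$. The logarithmic transform of $\lambda f$ is $F-\kappa$, where $e^{-\kappa}=\lambda$. Assume $\operatorname{Re}\kappa\ge\tau$.

Fix $q$. Let $P_n(w)$ be the sum $Z_n^{R,s}(D(q,3),w)$ for the map $F-\kappa$. Let $Q_n(w)$ be the sum $Z_n^{R-\rho,s}(D(q,\rho),w)$ for $F$. We claim that
$$P_n(w)\le C_1^nQ_n(w')\qquad\text{whenever }|w-w'|\le\tau.\tag{9}$$
For $n=0$, this follows by translation. For the inductive step we may assume $\operatorname{Re}w\ge R$. Let $\varphi$ run over the inverse branches of $F$, one from each translation class. Then
$$P_{n+1}(w)=\sum_\varphi\sum_{u\equiv w+\kappa}|\varphi'(u)|^sP_n(\varphi(u)),\qquad Q_{n+1}(w')=\sum_\varphi\sum_{u'\equiv w'}|\varphi'(u')|^sQ_n(\varphi(u')).$$
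Put $Y=\operatorname{Re}(w+\kappa)\ge\operatorname{Re}w'$. Lemma 1 gives a set $\Gamma_u$ of points $u'\equiv w'$ with $|\varphi(u')-\varphi(u)|\le\tau$. With the inductive hypothesis, it yields
$$|\varphi'(u)|^sP_n(\varphi(u))\le\frac{C_1^{n+1}}Y\sum_{u'\in\Gamma_u}|\varphi'(u')|^sQ_n(\varphi(u')).$$
Each $u'$ lies within $3Y$ of at most $Y$ points $u$. Summing proves (9).

Thus $P_n(q)\le C_2C_1^n$. By (4), Proposition 3 applies to $F-\kappa$ with exponent $s+\delta$. For small $\lambda$, the map $\lambda f$ sends $D(0,e^{R+\rho})$ into itself, so every orbit in its Julia set lifts to an $(R+\rho)$-high orbit. Hence $\dim(J(\lambda f)\setminus I(\lambda f))\le s+\delta$, which proves (8).

**Part (c).** Suppose $z$ escapes and $\omega(z)>0$. The hypothesis gives $\log D_{n+1}\ge cY_n$ for large $n$. Hence $Y_{n+1}\ge e^{\eta Y_n}$ eventually, for some $\eta>0$.

By finite order, $m(x)=\log\max_{|\zeta|=e^x}|f(\zeta)|$ satisfies $m(x)\le e^{\beta x}$ for large $x$, with some $\beta\ge\eta$. Put $T=2\beta/\eta$. For large $x$ and $n$,
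$$Y_n\ge Tx\quad\Longrightarrow\quad Y_{n+1}\ge e^{2\beta x}\ge Tm(x).$$
By induction, $e^z\in A(f)$. So (6) gives $\dim(I(f)\setminus A(f))\le\Theta$. Equality holds because this set contains $L(f)$.

For exponential and cosine maps, $|f'/f|\to1$ as $|f|\to\infty$. The sum in (5) is $O((\log|w|)^{1-s})$ for every $s>1$, so $\Theta=1$. ∎

## 4. A lower bound from Hausdorff content

Theorems B and C use the following analogue of McMullen's density criterion [Mc].

**Lemma 6.** *Given $0<s<2$, $a>0$ and $r\ge1$, there is $B>0$ with the following property. Let $W\subset\mathcal T$ be nonempty and closed in $\mathbb C$. Suppose that every $\zeta\in W$ satisfies $\operatorname{Re}F(\zeta)\ge100B$ and*
$$H^s(W\cap D(w,r))\ge a\qquad\text{for all }w\in D(F(\zeta),B).$$
*Then there is a set of dimension at least $s$ whose orbits satisfy the following: for every $n$, some $\zeta\in W$ has $|z_n-\zeta|\le1$ and $|z_{n+1}-F(\zeta)|\le B$.*

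*Proof.* Put $B_\zeta=\overline D(F(\zeta),B)$, $X_0=\mathbb C$ and $X_{n+1}=\bigcup_{\zeta\in W}\varphi_\zeta(X_n\cap B_\zeta)$. These sets are closed and decreasing. Their intersection is forward invariant and, by (1), has the required orbit property. We prove by induction that
$$H^s(X_n\cap B_\zeta)\ge c_0B^s\qquad(\zeta\in W),\tag{10}$$
with an absolute constant $c_0\le1$. By compactness, the bound then passes to the intersection. The case $n=0$ is clear.

Assume (10) for $n$. By Koebe's theorem, each $\zeta\in W$ is the centre of a disc of radius $r_\zeta=2B/|F'(\zeta)|<1$ in which $X_{n+1}$ has content at least $c_0r_\zeta^s/16$. We deduce that, for every $w$,
$$H^s(X_{n+1}\cap D(w,2r))\ge c_1H^s(W\cap D(w,r)),\tag{11}$$
where $c_1$ depends only on $c_0$.

To see this, choose among these discs a family $O_i$, with radii $r_i$ and centres in $W\cap D(w,r)$, such that the $2O_i$ are disjoint and the $10O_i$ cover that set. Let $\{U_j\}$ cover $X_{n+1}\cap D(w,2r)$. If $O_i$ meets some $U_j$ of diameter at least $r_i$, then $10O_i$ lies within $11\operatorname{diam}U_j$ of $U_j$. For each remaining $i$, all sets $U_j$ meeting $O_i$ lie in $2O_i$. Summing over those $i$ gives $\sum r_i^s\le(16/c_0)\sum(\operatorname{diam}U_j)^s$. The enlarged $U_j$ and the remaining discs $10O_i$ cover $W\cap D(w,r)$, which proves (11).

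Now place $N\asymp(B/r)^2$ discs $D(w_i,2r)$ in $B_\zeta$, with centres on a square grid of mesh $8r$. A set of diameter $\delta\in[r,B]$ meets at most $C_3N(\delta/B)^s$ of them, where $C_3\ge1$ is absolute. Take $c_0=1/(2C_3)$.

Suppose a cover of $X_{n+1}\cap B_\zeta$ has $s$-sum less than $c_0B^s$. Its members of diameter at least $r$ meet at most half the discs, and each smaller member meets at most one disc. By (11), the $s$-sum is at least $c_1aN/2$. Since $s<2$, this is a contradiction when $B$ is large in terms of $s,a,r$. ∎

## 5. Proof of Theorem B

We use the classical estimates [PS, Part III, Problems 158–160]:
$$E(z)=-1/z+O(|z|^{-2})\ \text{ off }G,\qquad E(z)=\exp(e^z)+O(1)\ \text{ in }G.\tag{12}$$
Rempe and Stallard showed that $E\in\mathcal B$ and $\dim I(E)=1$ [RS, Corollary 1.4].

Quasiconformally equivalent maps in $\mathcal B$ are quasiconformally conjugate on $J_R$ for large $R$ [Re, Theorem 1.1]. Quasiconformal maps preserve the property of having dimension less than 2 [GV]. So every value in Theorem B lies in $[1,2)$. To attain these values, we bend the half-strip $G$ along a snowflake curve.

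**The deformation.** Fix $1<s<2$, put $\beta=1/s$, and choose $\alpha\in(1/2,\beta)$. There is a Koch-type arc with a parametrization satisfying
$$|\Phi(x)-\Phi(y)|\asymp|x-y|^\alpha$$
(see [As]). A limit of rescalings gives such a map on all of $\mathbb R$. It is quasisymmetric, so it extends to a quasiconformal map $\Phi$ of the plane [Tu].

By (12), $h=-1/E$ equals $z+O(1)$ when $|\operatorname{Im}z|$ is large. By Cauchy's estimate, $|h'-1|<1/2$ on $U=\{|\operatorname{Im}z|>C\}$ if $C$ is large. Thus $h$ is injective on each of the two half-planes, and their images are disjoint. So $E$ is injective on $U$.

Let $\mu$ be the push-forward under $E|_U$ of the Beltrami coefficient of $\Phi$, extended by zero. For $|t|<1/\|\mu\|_\infty$, let $\psi_t$ and $\phi_t$ be the quasiconformal maps fixing $0$ and $1$ with coefficients $t\mu$ and $tE^*\mu$. Then
$$g_t=\psi_t\circ E\circ\phi_t^{-1}$$
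is entire and quasiconformally equivalent to $E=g_0$. The maps $\phi=\phi_1$ and $\Phi$ have the same Beltrami coefficient on $U$.

**Large-scale geometry of $\phi$.** Let $x_k\in\mathbb R$ and $r_k\to\infty$. Normalize $\phi(x_k+r_kz)$ and $\Phi(x_k+r_kz)$ by affine maps so that they fix $0$ and $1$. Along a subsequence, they converge to quasiconformal maps $\phi_\infty$ and $\Phi_\infty$.

Their coefficients agree where $|\operatorname{Im}z|>C/r_k$. Hence $\phi_\infty\circ\Phi_\infty^{-1}$ is conformal off the null set $\Phi_\infty(\mathbb R)$, and so is the identity.

Put $\ell(x,r)=|\phi(x+r)-\phi(x)|$. It follows that $\ell(x,2r)/\ell(x,r)$ is asymptotic to the corresponding ratio for $\Phi$ as $r\to\infty$, uniformly in $x\in\mathbb R$. Multiply these ratios over dyadic scales, and use $\beta>\alpha$ and quasisymmetry. With $d_N=|\phi(N)|$, we obtain
$$\ell(x,r)\ge c(r/N)^\beta d_N\qquad(N\le x\le2N,\ 1\le r\le2N).\tag{13}$$

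**Content of the deformed half-strip.** For a large integer $N$, let $\Omega_N=\phi([N,2N]\times[0,1])$. We claim that
$$H^s(\Omega_N)\ge cd_N^s.\tag{14}$$
By (13) and quasisymmetry, the image of each of the $N$ unit squares contains a disc of radius $r_N=cN^{-\beta}d_N$. Spread mass $1/N$ uniformly over each of these discs.

Let $X\subset\Omega_N$ have diameter $\delta$, and put $r=\operatorname{diam}\phi^{-1}(X)$. If $r\ge1$, then (13) and quasisymmetry give $\delta\ge c(r/N)^\beta d_N$. So $X$ has mass at most $3r/N\le C(\delta/d_N)^s$. If $r<1$, then $X$ meets at most two discs, and its mass is at most
$$\frac2N\min\{1,(\delta/r_N)^2\}\le\frac2N(\delta/r_N)^s\le C(\delta/d_N)^s.$$
This proves (14).

On $\Omega_N$ we have $|z|\asymp d_N$, and also $d_{N+1}\asymp d_N\to\infty$. On the original rectangle, $|E|\ge\exp(e^N/2)$. Quasiconformal maps satisfy power bounds at infinity, so $|g_1(z)|\ge|z|^3$ on $\Omega_N$ for large $N$.

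Normalize $g_1$ as in Section 2, and take
$$W=\{\zeta\in\mathcal T:\operatorname{Re}F(\zeta)\ge2\operatorname{Re}\zeta\ge2R\}.$$
There is a fixed $r$ such that, whenever $\operatorname{Re}w$ is large, $\exp D(w,r)$ contains one of the rescaled sets $\Omega_N$ with $d_N\asymp|e^w|$. The exponential is $O(d_N)$-Lipschitz on this disc. By (14), Lemma 6 therefore applies for large $R$. The resulting orbits satisfy $Y_0\ge R-1$ and $Y_{n+1}\ge2(Y_n-1)-B$, so they escape. Hence $\dim I(g_1)\ge s$.

**Intermediate values.** We use [Re, Proposition 3.6]. It states that if the equivalences in a family $g_t\in\mathcal B$ depend holomorphically on $t$, then over any relatively compact parameter domain $V\ni t_0$ some set $J_R(g_{t_0})$ moves holomorphically, with the motion conjugating $g_{t_0}$ to $g_t$.

Take $V$ to be a disc containing $[0,1]$. By [Sl], the motion extends to $K$-quasiconformal maps of the plane, with $\log K$ at most the hyperbolic distance $d_V(t,t_0)$. So
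$$\dim I(g_t)\ge e^{-d_V(t,t_0)}\dim I(g_{t_0})\qquad(t,t_0\in[0,1]).$$
Thus $\dim I(g_t)$ is continuous on $[0,1]$ and takes every value in $[1,s]$. Since $s<2$ was arbitrary, Theorem B follows. ∎

## 6. Proof of Theorem C

We use the following observation twice. Let $\eta$ be holomorphic on $\mathbb H$ with $|\eta|\le1/3$. The function $\Lambda(v)=v+\log(1+\eta(v)e^{-v})$ is within $1/2$ of the identity. By Cauchy's estimate, $|\Lambda'-1|<1/2$ for $\operatorname{Re}v>1$, so $\Lambda$ is univalent there. Hence $\chi(w)=\Lambda^{-1}(w+2)$ maps $\mathbb H$ conformally onto $\{v\in\mathbb H:|e^v+\eta(v)|>e^2\}$, and
$$e^{-2}(e^{\chi}+\eta\circ\chi)=\exp,\qquad|\chi(w)-w-2|<1/2,\qquad|\chi'|\le2.$$

**Construction.** Put $u(z)=e^{-2-A}E(z-4\pi i)$, with $A$ large, and let $\Sigma=G+4\pi i$. By (12), $|u|\le1/4$ off $\Sigma$ and on the part of $\Sigma$ where $\operatorname{Re}e^z\le A$. Apply the observation in the coordinate $v=e^z-A$. We find that $\{|u|>1\}$ is the conformal image of $\mathbb H$ under
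$$\theta(w)=\operatorname{Log}(\chi(w)+A)+4\pi i,$$
with $u\circ\theta=\exp$ and $|\theta'(w)|\le4/|w+1|$.

For a nonempty set $\mathcal K$ of positive integers and integers $m_k\ge k$, define
$$f(z)=e^{-2}\sum_{k\in\mathcal K}u(2^{-k}z)^{m_k}.$$
The half-strips $2^k\Sigma$ are disjoint, and the $k$th term has modulus at most $4^{-k}$ off $2^k\Sigma$. So $f$ is entire, and $|f|<1$ outside the sets $2^k\theta(\mathbb H)$.

In the coordinate $z=2^k\theta(v/m_k)$, we have $e^2f=e^v+\eta_k(v)$ with $|\eta_k|\le1/3$. Apply the observation again. The set $\{|f|>1\}$ is the disjoint union of the images of $\mathbb H$ under the conformal maps $\theta_k=2^k\theta(\chi_k/m_k)$, and
$$f\circ\theta_k=\exp,\qquad|\theta_k'(w)|\le\frac{16\cdot2^k}{|w+m_k|}.$$
Thus $f$ is a covering over $\{|w|>1\}$. It belongs to $\mathcal B$ and is normalized as in Section 2. For $s>1$ and $|w|>1$,
$$\sum_{z\in2^k\Sigma,\ f(z)=w}|f(z)/f'(z)|^s\le C_s2^{ks}(m_k+\log|w|)^{1-s}.\tag{15}$$

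Fix a closed disc $Q$ of radius less than 1 on which $3/10<\log|u(e^z)|<1/3$. Put $Q_k=Q+k\log2+2\pi i\mathbb Z$. For large $k\in\mathcal K$,
$$m_k/4\le\operatorname{Re}F\le m_k/3\quad\text{on }Q_k.\tag{16}$$

**Part (a).** Take $\mathcal K=\mathbb N$ and $m_k=\lceil k^p\rceil$. Since $|z|\ge2^k$ on $2^k\Sigma$, (5) and (15) give $\Theta\le1+1/p$.

For any $s<2$, Lemma 6 applies with $r=10$ to $W=\bigcup_{k\ge k_0}Q_k$, provided $k_0$ is large. By (16), the resulting orbits satisfy $Y_{n+1}\asymp Y_n^p$. They escape, and $\log Y_n=O(p^n)$. Hence $\dim I^b(f)=2$. Theorem A(a) now forces $\Theta=1+1/p$.

**Part (b).** Let $\mathcal K$ be a union of disjoint integer blocks $[N_j,8N_j]$, with $m_k=8N_j$ on the $j$th block. Let $W_j$ be the union of the $Q_k$ in that block.

By (16), $\operatorname{Re}F\in[2N_j,3N_j]$ on $W_j$. This interval lies well inside $[N_j\log2,8N_j\log2]$. So, for each $s<2$ and all large $j$, Lemma 6 applies to $W_j$. It produces $(N_j/2)$-high orbits with bounded real parts. Hence $\dim L(f)=\Theta=2$, however the blocks are chosen.

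Let $f_j$ be the sum over the first $j$ blocks. We show that $\dim I(f_j)\le1$, by a covering argument as in [St]. The set $X=\{z:|f_j^n(z)|\ge R\text{ for all }n\ge0\}$ lies in a fixed half-strip. Given $s>1$, cover it by discs $D(w_i,1)$ with $|w_i|\ge R$ and $\sum|w_i|^{-s}=O(R^{1-s})$. Since $X\subset f_j^{-1}(X)$, (15) and Koebe's theorem give, for large $R$,
$$H^s(X)\le C\sum_i|w_i|^{-s}H^s(X\cap D(w_i,1))\le\tfrac12\min\{2^s,H^s(X)\}.$$
Thus $H^s(X)=0$, as required.

For an entire function $g$, define the compact set
$$T_j(g)=\{z:|z|\le j,\ |g^n(z)|\ge a_n\text{ for all }n\ge j\}.$$
Since $T_j(f_j)\subset I(f_j)$, it lies in an open set $U_j$ with $H^{1+1/j}(U_j)<2^{-j}$. By compactness, $T_j(g)\subset U_j$ for every $g$ sufficiently close to $f_j$ in the locally uniform topology.

We have $|f-f_j|\le4^{-N_{j+1}}$ on $|z|\le2^{N_{j+1}}$. Choosing each $N_{j+1}$ large therefore ensures $T_i(f)\subset T_j(f)\subset U_j$ for all $i\le j$. Thus $\dim T_i(f)\le1$ for every $i$, which proves the main assertion.

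For $a_n=n$, the union of these sets contains $A(f)$. Since $A(f)$ contains nontrivial continua [RiS], we get $\dim A(f)=1$. ∎

## 7. Proof of Theorem D

In this section, $z_n=\lambda_ne^{z_{n-1}}$.

**Step 1: a covering estimate.** This refines the covering in [BK, §5]. Fix $0<t\le1$, and put $s=1+t$ and $K=2/t$. Fix a reference orbit $(w_n)$, and set $y_n=\big|\log|z_n/w_n|\big|$. Then $y_{n+1}=|\operatorname{Re}z_n-\operatorname{Re}w_n|$.

We claim that, outside an $H^s$-null set, every point with $|z_k|\ge a_k$ for all $k\ge1$ satisfies
$$y_{n+1}>2^n|z_n|(1+y_n)^{-K}\qquad\text{for all large }n.\tag{17}$$

Fix $n$. Let $P_n$ be the set of values of $z_n$ for which this inequality fails. For $1\le k\le n$, let $P_{k-1}$ be the preimage of $P_k\cap\{|\zeta|\ge a_k\}$ under $\lambda_k\exp$. For $k<n$, put $h_k=H^s(P_k\cap\{0\le\operatorname{Im}\zeta\le2\pi\})$.

Let $A_j=\{e^j\le|\zeta|\le e^{j+1}\}$. The logarithm is $Ce^{-j}$-Lipschitz on each half of $A_j$, so
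$$h_{k-1}\le C\sum_{j:\,e^{j+1}\ge a_k}e^{-js}H^s(P_k\cap A_j).$$
For $k<n$, periodicity and $\inf a_k>0$ give $H^s(P_k\cap A_j)\le Ce^jh_k$. Hence $h_{k-1}\le Ca_k^{-t}h_k$.

The set $P_n\cap A_j$ lies in a rectangle of height $2e^{j+1}$ and width
$$\delta\le\min\Big\{2e^{j+1},\ C2^ne^j\big(1+\big|j-\log|w_n|\big|\big)^{-K}\Big\}.$$
Its content is at most $Ce^j\delta^t$. Since $Kt=2$, we obtain $h_{n-1}\le C2^n$. Therefore
$$h_0\le C^n(a_1\cdots a_{n-1})^{-t}.$$
These bounds are summable in $n$, which proves the claim.

**Step 2: dimension greater than 1 implies $(*)$.** Suppose $\dim I_a^b>s>1$. After passing to an iterate and renumbering, the closed set
$$X=\{z:a_n\le|z_n|\le b_n\text{ for all }n\ge1\}$$
has dimension greater than $s$. By Frostman's lemma, it carries a probability measure vanishing on $H^s$-null sets.

By Step 1 and Fubini's theorem, we can choose $z,w\in X$ so that (17) holds both as written and with $z$ and $w$ interchanged. Let $m_n$ and $M_n=m_ne^{y_n}$ be the smaller and larger of $|z_n|,|w_n|$. For large $n$,
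$$y_{n+1}>2^nM_n(1+y_n)^{-K}\ge c2^n.$$
Put
$$a'_n=m_n(1+y_n)^K,\qquad b'_n=M_n(1+y_n)^{-K}.$$
Then $a'_n\to\infty$, and $a_n\le a'_n<b'_n\le b_n$ for large $n$.

The interval $V_n$ is obtained from the interval between $\operatorname{Re}z_n$ and $\operatorname{Re}w_n$ by removing length $K\log(1+y_{n+1})$ at each end. Hence, for large $n$,
$$|V_n|\ge y_{n+1}/2\ge b'_n.\tag{18}$$
Since $y_{n+1}\le2m_ne^{y_n}$ and $K\ge2$, one endpoint of $V_n$ has modulus at most
$$m_n+K\log(1+y_{n+1})\le m_n+K(2m_n+y_n)=o(a'_n).$$
This proves $(*)$.

**Step 3: $(*)$ implies dimension 2.** For large $n$, consider the disjoint boxes $[x,x+1]\times[y,y+\pi]$ contained in $V_n\times\mathbb R$, with $x\in2\mathbb Z$ and $y+\arg\lambda_{n+1}\in2\pi\mathbb Z$. The map $\lambda_{n+1}\exp$ sends each box onto an upper half-annulus with radii $r$ and $er$, both in $[a'_{n+1},b'_{n+1}]$.

By $(*)$, the interval $V_{n+1}\cap[-r,r]$ has length at least $r/2$. So the boxes of the next generation contained in this half-annulus fill a fixed proportion of its area.

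Start with one box at a large time $N$ and pull back successive generations. The inverse branches contract and have uniformly bounded distortion by Koebe's theorem. We obtain nested families with density at least $c$ at each step, and diameters at most $C/(a'_{N+1}\cdots a'_{N+k})$ at depth $k$. By McMullen's criterion [Mc, Proposition 2.2], their intersection has dimension at least
$$2-\limsup_{k\to\infty}\frac{(k+1)\log(1/c)}{\log(a'_{N+1}\cdots a'_{N+k})-\log C}=2.$$
Its preimage under $z\mapsto z_N$ lies in $I_a^b$.

**Step 4: the autonomous criterion.** If $(*)$ holds, then Steps 3 and 2 provide sequences satisfying (18). Thus $b'_{n+1}\ge a_{n+1}e^{b'_n}$. For large $N$, induction gives $c_n\le b'_n\le b_n$.

Conversely, suppose $c_n\le b_n$ for $n\ge N$. Take $a'_n=4a_n$ and $b'_n=c_n$. For large $n$, the interval $V_n$ has length $c_n-\log4\ge b'_n/2$, and its left endpoint lies in $[0,a_n+\log4]\subset[0,a'_n/2]$. So $(*)$ holds. ∎
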